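\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Stable naked singularities and the breakdown of constant mean curvature foliations in symmetric vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

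\begin{document}
\maketitle
\sloppy

\section{Introduction}

We show that, in large dimension, smooth solutions of the vacuum Einstein equation form naked singularities which persist under all small perturbations with the same symmetry.

\begin{theo}
\label{t.main}
Let $m$ be a sufficiently large integer, $n=(15m^2+5m)/2$ and $G=O(4m+1)\times O(3m)$. There are an open manifold $\Sigma$ and a closed manifold $\widehat\Sigma$, both of dimension $n+1$, on which $G$ acts with cohomogeneity one, and which have the following properties.

\smallskip\noindent
(i) Among the smooth, complete, $G$-invariant, asymptotically conical vacuum data on $\Sigma$, there is a non-empty open set of data whose developments have an incomplete future null infinity.

\smallskip\noindent
(ii) Among the smooth $G$-invariant vacuum data on $\widehat\Sigma$, there is a non-empty open set of data whose developments contain a maximal Cauchy hypersurface but admit no CMC time function. In each of them, the mean curvatures of the CMC Cauchy hypersurfaces are bounded from above, and the future of some point meets none of these hypersurfaces.

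\smallskip\noindent
In both cases, the developments are extendible as $C^2$ Lorentzian manifolds.
\end{theo}

\emph{Vacuum data} are solutions of the constraint equations for $\mathrm{Ric}=0$, with the topology of $C^\infty$ convergence on compact sets. Their \emph{development} is the maximal globally hyperbolic one \cite{CG}. We call data on $\Sigma$ \emph{asymptotically conical} if, outside a fixed compact set, they are induced on the slice $t=0$ by a generalized Schwarzschild metric
\begin{equation}
\label{e.schw}
-h\,dt^2+h^{-1}dr^2+r^2g_*,\qquad h=1-\mathrm{const}\cdot r^{1-n}.
\end{equation}
Here $g_*$ is a fixed Einstein metric on the principal orbit, with $\mathrm{Ric}=(n-1)g_*$. Consider an outgoing null hypersurface of \eqref{e.schw}, and the ingoing radial null geodesics which leave it with initial speed $-1$ in the variable $r$. Future null infinity is \emph{incomplete} if their affine lengths in the development stay bounded as $r\to\infty$. This is the usual definition of a naked singularity \cite{Chr3,RSR}.

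The \emph{mean curvature} of a spacelike hypersurface is minus the divergence of its future unit normal. A \emph{CMC time function} is a time function whose level $\theta$ is a Cauchy hypersurface of constant mean curvature $\theta$.

\bigskip

In dimension $2+1$, vacuum spacetimes have constant curvature, and the phenomenon in (ii) does not occur. Andersson, Moncrief and Tromba \cite{AMT} showed that one CMC Cauchy surface of higher genus generates a global foliation. Barbot, B\'eguin and Zeghib \cite{BBZ} proved that every spatially compact maximal globally hyperbolic spacetime locally modelled on $AdS_3$ has a CMC time function. Constant curvature in higher dimension is treated in \cite{ABBZ}.

These results belong to a program of Eardley and Moncrief \cite{EM}, who proposed to approach cosmic censorship through global existence in CMC time. Rendall \cite{Ren} (see also \cite{And}) conjectured that, in dimension $3+1$, a spatially compact vacuum development of positive Yamabe type which contains one CMC Cauchy hypersurface is foliated by such hypersurfaces, with mean curvature running through $\RR$. He pointed out that naked singularities could force a restriction to generic data, and that in higher dimension this restriction, at least, should be needed. Item (ii) shows that, within a symmetry class, it is not enough.

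\bigskip

The second motivation is cosmic censorship itself. Its weak form predicts a complete null infinity for generic data, and its strong form an inextendible development. The standard tests use symmetry classes with a two-dimensional orbit space. For the spherically symmetric scalar field, Christodoulou constructed naked singularities of finite regularity \cite{Chr1} and proved that they are unstable under rough perturbations \cite{Chr2}. Stability results for the same non-smooth solutions were recently obtained by Singh and Zheng \cite{SZ,Zhe}. For fluids, naked singularities arise from smooth data \cite{GHJ}, and dust is known to obstruct CMC foliations \cite{IR}.

In vacuum, such symmetry classes exist in higher dimension, as observed by Bizo\'n, Chmaj and Schmidt \cite{BCS}; see also \cite{DH}. An and Zhang \cite{AZ} found self-similar naked singularities in dimension $5+1$, and Rodnianski and Shlapentokh-Rothman \cite{RSR,SR} constructed examples of finite regularity in dimension $3+1$. Numerical work on black strings \cite{LP} suggests generic violations in higher dimension. To our knowledge, Theorem~\ref{t.main} is the first proof that weak cosmic censorship fails for an open set of smooth data in a symmetry class of the vacuum equation.

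\subsection*{Sketch of the proof of Theorem~\ref{t.main}}

The principal orbit is a Stiefel manifold, and $g_*$ is one of Jensen's Einstein metrics \cite{Jen}. The Ricci-flat cone $dr^2+r^2g_*$ has an infinitesimal deformation which decays like $r^{-\gamma}$, and the example is chosen so that
$$\gamma<1.$$
In section~\ref{s.static}, we construct a complete Ricci-flat metric on $\Sigma$ which approaches the cone along this deformation. It is a relative of B\"ohm's metrics \cite{Boh}. When its core has size $\lambda$, it differs from the cone by about $\lambda^\gamma r^{-\gamma}$.

A weak incoming gravitational wave can drive the coefficient of $r^{-\gamma}$ through zero at some time $T$. Heuristically, the core then shrinks like $\lambda\sim(T-t)^{1/\gamma}$. Since $\gamma<1$, this is much slower than light. The core should therefore remain almost static until the end, and no horizon should form. Such a slow concentration of a static solution is called type II blow-up. It is known, for specially prepared data, for supercritical wave equations \cite{Col,GIN} and for the Ricci flow \cite{Sto}.

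The proof does not need the rate. In section~\ref{s.estimates}, we show that slightly more than $n/2$ time derivatives of the solution remain small as long as it exists, however small the core becomes. The highest one is controlled by an $r^p$-weighted estimate of the type introduced by Dafermos and Rodnianski \cite{DR}, and the others by the static linearized operator. These bounds force the coefficient of $r^{-\gamma}$ to stay essentially non-negative, while linear theory makes it negative. So the solution breaks down (section~\ref{s.sing}). The same bounds give both parts of the theorem (sections~\ref{s.open} and~\ref{s.closed}).

\begin{rema}
We claim nothing in dimension $3+1$, nor for perturbations which break the symmetry. The end of $\Sigma$ is conical and not Euclidean. We also leave open the precise behaviour of the curvature near the singular point.
\end{rema}

\section{A short presentation of the symmetric Einstein equation}
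\label{s.sym}

\subsection{The orbits}

Let $\Sigma$ be the set of pairs made of an orthonormal $3m$-frame of $\RR^{4m+1}$ and a vector orthogonal to this frame. It is a vector bundle of rank $m+1$ over a Stiefel manifold, and $G$ acts on it naturally. We call its zero section the \emph{core}. Let $\widehat\Sigma$ be the double of the unit disc bundle.

Every orbit other than the core is a copy of $O(4m+1)/O(m)$, with isotropy group $O(m)\times O(3m)$. Its tangent space is
$$\RR^m\oplus\RR^{3m}\oplus(\RR^m\otimes\RR^{3m})\oplus\Lambda^2\RR^{3m}\subset\mathfrak{so}(4m+1).$$
Let $d_1,\dots,d_4$ be the dimensions of these summands, so that $\sum d_i=n$. The summands are irreducible, non-trivial and pairwise inequivalent. An invariant metric $g_y$ is therefore obtained by multiplying $-\frac12\mathrm{tr}(XX')$ by a factor $g_i=e^{2y_i}$ on the $i$-th one, where $y\in\RR^4$. The formula of \cite{WZ} gives its scalar curvature:
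$$S=(4m-1)\sum_{i=1}^3\frac{d_i}{g_i}+\frac{(3m-2)d_4}{2g_4}-\frac{d_3}2\,\frac{g_1^2+g_2^2+g_3^2}{g_1g_2g_3}-\frac{d_4}2\Big(\frac{g_4}{g_2^2}+\frac{mg_4}{g_3^2}\Big).$$
Its Ricci eigenvalues are $R_i=-(2d_i)^{-1}\partial S/\partial y_i$.

We endow $\RR^4$ with the scalar product $\la v,w\ra=\frac1n\sum d_iv_iw_i$, for which $\one=(1,1,1,1)$ is a unit vector. The differential $R_y$ of $R=(R_i)$ is self-adjoint, and we have $R_y\one=-2R$ and $\la R,\one\ra=S/n$.

The quantities $\rho_i=g_1R_i/(4m)$ only depend on $Y=(b,a,c)=(g_1,g_2,g_4)/g_3$:
\begin{align*}
4m\rho_1&=4m-1+\tfrac{3m}{2a}(b^2-a^2-1),\\
4m\rho_2&=(4m-1)\tfrac ba+\tfrac m{2a}(a^2-b^2-1)-\tfrac{3m-1}{2a^2}\,bc,\\
4m\rho_3&=(4m-1)b+\tfrac1{2a}(1-a^2-b^2)-\tfrac{3m-1}2\,bc,\\
4m\rho_4&=b\big(\tfrac{3m-2}{2c}+\tfrac c{2a^2}+\tfrac{mc}2\big).
\end{align*}
They are smooth at $b=0$ and converge as $m\to\infty$. So does the vector field
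$$\cY_m=2\big(b(\rho_1-\rho_3),\,a(\rho_2-\rho_3),\,c(\rho_4-\rho_3)\big),$$
which is a reparametrized backward Ricci flow. We denote its limit by $\cY_\infty$.

\begin{lemma}
\label{l.flow}
The point $Y_+=(1,\frac32,\frac32)$ is a zero of $\cY_\infty$, with eigenvalues $\frac14(1\pm\sqrt7)$ and $1$. An orbit $Y^\infty(\tau)$ goes from $Y_-=(0,1,\frac32)$ to $Y_+$ inside the triangle
$$\Delta=\{c=\tfrac32,\ 0\le b\le1,\ 1\le a\le1+\tfrac b2\}.$$
At $Y_-$, the linear part of the first two components of $\cY_\infty$ is $\frac12(b,a-1)$. The limit of $\rho_1$ is positive on $\Delta$.
\end{lemma}

\begin{proof}
The last component of $\cY_\infty$ is $b(c-\frac12)(c-\frac32)$. On the plane $c=\frac32$, the limits of $\rho_3$ and $\rho_4$ are $7b/16$. The first two components are there $b\Pi_1/(8a)$ and $\Pi_2/(8a)$, with
$$\Pi_1=6b^2-7ab+16a-6a^2-6,\qquad \Pi_2=16ab+2a(a^2-b^2-1)-9b-7a^2b.$$
Their Jacobian matrix at $Y_+$ has rows $(\frac18,-\frac34)$ and $(-\frac9{16},\frac38)$, whence the eigenvalues. The stable direction has slope $da/db=(2\sqrt7-1)/6>\frac12$. So one branch of the stable manifold starts in $\Delta$.

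On the side $a=1$, we have $\Pi_1=6b^2-7b+4>0$ and $\Pi_2=-2b^2$. On the side $a=1+\frac b2$, we have $\Pi_1=(1-b)(4-b)$ and $\Pi_2-\frac b2\Pi_1=3b^2(1-b)$. As $\Pi_1$ is concave in $a$, it is positive on $\Delta\setminus\{Y_+\}$. Hence the branch, followed backward, stays in $\Delta$, and $b$ decreases to $0$ along it. The last two assertions are read on the formulas.
\end{proof}

\paragraph{Definition of the metric $g_*$ and of the exponent $\gamma$.}
For large $m$, the field $\cY_m$ has a zero $Y^m_+$ close to $Y_+$. It defines an Einstein metric $g_*=g_{y_*}$, which we normalize by $R(y_*)=(n-1)\one$. The differential of $\cY_m$ at $Y^m_+$ is conjugate to $\frac{\rho_3}{n-1}R_y(y_*)$ acting on $\one^\perp$, and $\rho_3\to7/16$.

Let $B_*$ be the largest self-adjoint solution on $\one^\perp$ of
$$B_*^2+(n-1)B_*=R_y(y_*).$$
Its eigenvalues tend to $\frac47(1\pm\sqrt7)$ and $\frac{16}7$, and $\frac47(\sqrt7-1)=0.9404\ldots$ Thus, for large $m$, two of them exceed $2$, and the third one is $-\gamma$ with
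$$0.94<\gamma<0.941.$$

\subsection{Bondi coordinates}
\label{ss.bondi}

The group $G$ acts by isometries on the development of invariant data. By Schur's lemma, the metric is the sum of $g_y$ and of a Lorentzian metric on the two-dimensional orbit space. The core sweeps out a timelike boundary curve of the orbit space, which we call the \emph{axis}. We set
$$x=\la y-y_*,\one\ra,\qquad r=e^x,\qquad \phi=y-y_*-x\one\in\one^\perp.$$
Let $u$ label the outgoing null rays. Where $\nabla r$ is spacelike and points outward, the metric can be written
$$-E\sigma^{-2}du^2-2E\sigma^{-1}du\,dx+g_y,\qquad E,\sigma>0.$$
Primes and dots stand for $\partial_x$ and $\partial_u$. We put
$$p=y',\qquad F=E\la R,\one\ra,\qquad\kappa=n-F.$$
The Einstein equation implies that $\Box y=R$, and that $\nabla^2x+\la dy,dy\ra$ is pure trace on the orbit space. We evaluate this tensor on $(\partial_x,\partial_x)$ and on $(\partial_u,\nabla x)$, and obtain
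\begin{gather}
p'+Fp-ER=\Phi,\qquad\mbox{where }\Phi=\sigma(2\dot y'+n\dot y),\label{e.wave}\\
(\log E)'=|p|^2+\kappa,\qquad(\log\sigma)'=\kappa,\label{e.constraint}\\
\partial_u\log E=2\la\dot y,\,p-\sigma\dot y\ra.\label{e.Edot}
\end{gather}
The ingoing null rays satisfy $dx/du=-1/(2\sigma)$.

We shall use the scale-invariant variable $z=(p,\Theta,b,a,c)$, where $\Theta=E/g_1$ and $\la p,\one\ra=1$. Since $ER=4m\Theta\rho$, equations \eqref{e.wave} and \eqref{e.constraint} give
\begin{equation}
\label{e.z}
z'=\cX(z)+\Phi,
\end{equation}
where $\Phi$ is added to the $p$-component. The vector field $\cX$ is smooth, including at $b=0$. The static cone ($\phi=0$, $E=r^2$, $\sigma=r$) is a zero $z_*$ of $\cX$.

The Riemannian metric $E\,dx^2+g_{y(x)}$ is scalar-flat exactly when $(\log E)'=|p|^2+\kappa$. It is Ricci-flat if $z$ is an orbit of $\cX$ on which $\kappa=|p|^2$.

\begin{rema}
\label{r.axis}
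Let $s$ be an affine parameter on the rays issuing from the axis. Then $g_1/s^2,g_2,g_3,g_4$ are smooth positive functions of $(u,s)$. So $r^{n/m}$ can replace $s$ as a smooth coordinate. It follows that $z$, $\dot y$ and $\log(\sigma r^{-n/m})$ are smooth functions of $(u,r^{n/m})$ up to the axis. By Cauchy stability, they depend continuously on the data, on compact sets.
\end{rema}

\begin{rema}
\label{r.continuation}
Away from the axis, the Einstein equation in double null coordinates is a semilinear wave system in dimension $1+1$. Its solutions continue smoothly as long as they are bounded in $C^1$ (compare \cite{DH}). It is enough to bound $x$, $\log E$, $\log\sigma$, $\phi$ and $d\phi$. The remaining first derivatives are then controlled by integrating the wave equations for $r$ and for the conformal factor.
\end{rema}

By \eqref{e.Edot}, the natural linearization of the left-hand side of \eqref{e.wave} is taken with $\delta y=\psi\in\one^\perp$ and $\delta\log E=2\la p,\psi\ra$. It is the operator $L\psi=\psi''+F\psi'+V\psi$, where
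$$V\psi=-ER_y\psi-2ER\la p,\psi\ra-2Ep\la R,\psi\ra+2Fp\la p,\psi\ra.$$
The matrix $V$ is a smooth function of $z$. It is self-adjoint and $V\one=0$. On $\one^\perp$, we have $V(z_*)=-R_y(y_*)$.

\section{A Ricci-flat metric on $\Sigma$}
\label{s.static}

\subsection{Construction}

\begin{prop}
\label{p.static}
Let $\theta=10^{-3}$. For large $m$, there is an orbit $z^0$ of $\cX$ which defines a smooth complete Ricci-flat metric on $\Sigma$ and tends exponentially to $z_*$ as $x\to+\infty$. Along this orbit,
\begin{equation}
\label{e.small}
1\le\kappa\le\theta n,\qquad\|V\|\le\theta n^2,\qquad\|V'\|+n|F'|\le\theta n^2\kappa.
\end{equation}
\end{prop}

\begin{proof}
For large $m$, the friction $F$ is large, and $\cX$ is a singular perturbation of $\cY_m$. In the first three steps, constants do not depend on $m$.

\smallskip\noindent\emph{Step 1. Reformulation.}
Let $\mu=1/\sum d_i\rho_i$, a function of $Y$. The formula for $S$ gives $1/\mu=mh_1+m^2bh_2$, where $h_1\to1-\frac38(a+a^{-1})$ and $h_2\to3+\frac{27}{16c}-\frac{9c}{16}$. Both limits are positive on $\Delta$. Near $\Delta$ and for $b\ge0$, the function $\mu$ is thus comparable to $1/(m+m^2b)$.

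We look for a solution $(y,q)(\tau)$, $\tau\in\RR$, with $q$ bounded, of
\begin{equation}
\label{e.tau}
y_\tau=q,\qquad(\mu q)_\tau=I(\rho-q),\qquad\mbox{where } I=1-\mu^2\textstyle\sum d_iq_i^2\ge\frac12.
\end{equation}
For such a solution, $\varsigma=\mu\sum d_iq_i$ is bounded and satisfies $\mu\varsigma_\tau=I(1-\varsigma)$. So $\varsigma=1$, which means that $d\tau=n\mu\,dx$ and $p=n\mu q$. Put $F=nI=n-|p|^2$ and $E=F/\la R,\one\ra$. Then \eqref{e.tau} reads $p'=ER-Fp$. As $\la R,\one\ra'=-2\la R,p\ra$, we also get $(\log E)'=2|p|^2$. Hence $z$ is an orbit of $\cX$ with $\kappa=|p|^2$.

\smallskip\noindent\emph{Step 2. A fixed point.}
Let $\eta=m^{-1/2}$ and $\omega(\tau)=\min(1,e^{2\tau/5})$. Let $\cE$ be the convex set of continuous maps $v:\RR\to\RR^4$ such that
$$|v_1|\le\eta,\qquad|v_i|\le\eta\omega\ \ (i\ge2),\qquad|v_i-v_3|\le\eta e^{-\tau/4}\ \ (\tau\ge0).$$
Given $v\in\cE$, we put $q=\rho(Y)+v$ and solve
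$$Y_\tau=2\big(b(q_1-q_3),a(q_2-q_3),c(q_4-q_3)\big).$$
Fix a large $\tau_0$, and note that $\frac14(\sqrt7-1)>\frac14$. The Lyapunov--Perron method gives a unique solution on $[\tau_0,\infty)$ which stays near $Y^m_+$ and has the same stable coordinate as $Y^\infty$ at $\tau_0$. It satisfies $|Y-Y^m_+|\lesssim e^{-\tau/4}$.

Continued backward, this solution follows $Y^\infty$ into a small neighbourhood of $Y_-$. Since $\frac25<\frac12$, Lemma~\ref{l.flow} then gives $b+|a-1|+|Y_\tau|\lesssim\omega$ for all $\tau$. The solution $Y$ depends continuously on $v$, and it tends uniformly to $Y^\infty$ as $m\to\infty$. Moreover $|\mu_\tau|\lesssim\mu$. We also have $1-I\lesssim1/m$, because $|q_3|+|q_4|\lesssim b+\eta$.

The second equation of \eqref{e.tau} says that $v$ is equal to the bounded solution $\tilde v$ of
\begin{equation}
\label{e.fast}
\mu\tilde v_\tau+(I+\mu_\tau)\tilde v=-(\mu\rho)_\tau.
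\end{equation}
The same scalar operator acts on each component. Let $w>0$ have a bounded logarithmic derivative. If a component of the right-hand side, or a difference of two components, is $O(\mu w)$, then by comparison the same holds for $\tilde v$. We use this with $w=1$, $\omega$ and $e^{-\tau/4}$. Since $\mu\lesssim1/m$, we find $\tilde v\in\cE$.

The map $v\mapsto\tilde v$ is continuous for locally uniform convergence, and its image is relatively compact. The Schauder--Tychonoff theorem provides a fixed point, hence the orbit $z^0$.

\smallskip\noindent\emph{Step 3. Proof of \eqref{e.small}.}
Let $w_1=w_2=1$ and $w_3=w_4=b+1/m$. The same comparison gives $|v_i|\lesssim\mu w_i$. By \eqref{e.fast}, the functions $\rho_i$, $q_i$ and their $\tau$-derivatives are then $O(w_i)$. Note that $\mu d_iw_i\lesssim1$. Therefore $\kappa=n\mu^2\sum d_iq_i^2$ and $\kappa_\tau$ are $O(n\mu)$.

The entries of $V$ are
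$$V_{ij}=-Fn\mu\,\frac{g_1}{4m}\frac{\partial R_i}{\partial y_j}-2Fn\mu^2d_j(\rho_iq_j+q_i\rho_j-q_iq_j).$$
They are $O(n^2\mu)$, and so are their $\tau$-derivatives. The norm of a self-adjoint matrix is its spectral radius. Hence $\|V\|\lesssim n^2\mu$ and $\|V'\|+n|F'|\lesssim n^3\mu^2$.

Finally, $\kappa=|p|^2\ge1$, and $\kappa\gtrsim nm\mu^2$ because $q_1$ is bounded away from $0$. This proves \eqref{e.small}, with $O(1/m)$ in place of $\theta$.

\smallskip\noindent\emph{Step 4. Smoothness at the core.}
Fix $m$ and let $\tau\to-\infty$. Then $\omega=O(b^{3/4})$. For $i\ge2$, the function $p_i$ and its derivative are $O(\omega)$. So $y_2,y_3,y_4$ converge, and the first two have the same limit. Moreover $p_1=n/m+O(\omega)$ and $\Theta=(n/m)^2+O(\omega)$.

If $s$ is arc length, this gives $d\sqrt{g_1}/ds=p_1/\sqrt\Theta=1+O(\omega)$. Thus the metric differs from a smooth connection metric on $\Sigma$, with flat fibres, by a tensor whose derivatives of order $j\le2$ are $O(s^{3/2-j})$. It is of class $C^{1,1/2}$ and weakly Ricci-flat, hence smooth in harmonic coordinates \cite{DK}. The normal exponential map of the core identifies the resulting smooth $G$-manifold with $\Sigma$.
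\end{proof}

\paragraph{Convention.} From now on $m$ is fixed and large, and constants may depend on it. We set
$$\gamma_1=0.945,\qquad\alpha=0.95,\qquad\beta=0.99,\qquad\nu=\beta-\alpha.$$

\subsection{The linearized operator}

As $x\to-\infty$, the orbit $z^0$ converges to a point $z_-$ of the curve of zeros of $\cX$ given by
\begin{equation}
\label{e.curve}
p=(n/m,0,0,0),\quad\Theta=(n/m)^2,\quad b=0,\quad a=1,\quad c\mbox{ arbitrary}.
\end{equation}
For a path $z$ defined on $(-\infty,x_1]$, we put
$$d(z)=\inf_{x_0\in\RR}\ \sup_{x\le x_1}|z(x)-z^0(x-x_0)|.$$
Let $K(x)=e^{-3nx/4}$ for $x\ge0$, and $K(x)=e^{-\gamma_1x}$ for $x\le0$. It is essential that the next estimate does not depend on the position $x_0$ of the core.

\begin{lemma}
\label{l.green}
Let $z$ be a continuous path with $d(z)$ small enough and $0\le x_1\le3$. Let $L$ be the associated operator. If $\psi$ and $\psi'$ are bounded, then
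$$|\psi|+|\psi'|\lesssim r^{-\gamma_1}|\psi(0)|+K*|L\psi|,$$
where $L\psi$ is extended by $0$ beyond $x_1$. The constant does not depend on $z$.
\end{lemma}

\begin{proof}
Consider the Riccati equation $B'+B^2+FB+V=0$, for self-adjoint operators on $\one^\perp$. By \eqref{e.small}, its forward flow preserves the ball $\|B\|\le n/10$ and contracts it at rate at least $3n/4$. So exactly one solution stays in this ball on $(-\infty,x_1]$. It depends continuously on $z$ for the uniform norm, and
$$L=(\partial_x+F+B)(\partial_x-B).$$

Along $z^0$, the operator $B$ tends exponentially to $B_*$ at $+\infty$. It tends to a limit $B_-$ at $-\infty$, and we claim that $B_-\ge0$. Write $S=\sum_\ell S_\ell$, where each $S_\ell$ is a constant multiple of $e^{-2\ell(y)}$ for a linear form $\ell$. Then
$$\la V\psi,\psi\ra=\frac{2}n\sum_\ell ES_\ell\,\big(\ell(\psi)-\la p,\psi\ra\big)^2.$$
At $z_-$, the only positive coefficient $ES_\ell$ is the one with $\ell(\psi)=\psi_1$, and $\la p,\psi\ra=\psi_1$. So $V(z_-)\le0$, which proves the claim.

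Consequently, if $d(z)$ is small, then $B\ge-\gamma_1$ outside an interval of bounded length. Put $\zeta=\psi'-B\psi$. Integrating $\zeta'+(F+B)\zeta=L\psi$ from $-\infty$, we get
$$|\zeta(x)|\le\int_{-\infty}^xe^{-3n(x-s)/4}|L\psi(s)|\,ds.$$
We conclude by integrating $\psi'=B\psi+\zeta$ from $0$. Indeed, for $x\le s$, the propagator of this equation from $s$ to $x$ is $O(e^{\gamma_1(s-x)})$.
\end{proof}

The function $\phi^0$ attached to $z^0$ satisfies $L(\phi^0)'=0$, by scale invariance. Hence $(\phi^0)''=B(\phi^0)'$. As $(\phi^0)'$ is non-zero and tends to $0$, we obtain
\begin{equation}
\label{e.tail}
\phi^0(x)=e^{-\gamma x}(\xi+o(1))\quad(x\to+\infty),\qquad B_*\xi=-\gamma\xi,\quad\xi\ne0.
\end{equation}
This expansion can be differentiated.

\subsection{Approximate orbits}

Near $z_*$, we use $(\phi,\phi',\log(E/r^2))$ as coordinates. The last one decouples in the linearization of $\cX$, with eigenvalue $1-n$. The other eigenvalues are those of $B_*$ and of $1-n-B_*$. So $z_*$ is hyperbolic. We write $z-z_*=(\zeta_0,\zeta_s,\zeta_u)$ according to the eigenvalues equal to $-\gamma$, smaller than $-2$, and larger than $2$. The coordinate $\zeta_0$ is a linear function of $(\phi,\phi')$, normalized to be $1$ at $(\xi,-\gamma\xi)$.

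The curve \eqref{e.curve} is normally hyperbolic. Indeed, the linearization along it is block triangular. The variable $b$ contributes the eigenvalue $2n/m$. The pair $(a,p_2-p_3)$ contributes the two roots of $X^2+FX=2(m+1)\Theta$. Each of $p_3,p_4,\Theta$ contributes $-F$.

\begin{lemma}
\label{l.shadow}
There is $\delta>0$ with the following property. Consider a sequence of solutions of \eqref{e.z}, with arbitrary forcing terms $\Phi$, on half-lines $(-\infty,x_1]$. Suppose that $d(z)\le\delta$, that $\Phi\to0$ in $L^1\cap L^\infty$, and that $z(x_1)\to z_*$. Then $d(z)\to0$.
\end{lemma}

\begin{proof}
\emph{Claim. For small $\delta$, an orbit of $\cX$ which is $2\delta$-close to $z^0$ on $\RR$ is a translate of $z^0$.}

\smallskip
Such an orbit lies in the unstable manifold of the curve \eqref{e.curve} and in the stable manifold of $z_*$. It suffices to check that their tangent spaces along $z^0$ intersect in a line. A common tangent vector gives a linearized solution $(\delta y,\delta\log E)$, with $\delta y\in\one^\perp$. It decays at $+\infty$ and grows at most linearly at $-\infty$.

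The function $D=\delta\log E-2\la p,\delta y\ra$ satisfies $D'=-FD$, so it vanishes. Hence $L\delta y=0$, and then $\delta y'=B\delta y$. Since $B_*$ has only one non-positive eigenvalue, the decaying solutions form a line. This proves the claim.

\smallskip
Translate the paths so that $|z-z^0|\le2\delta$. Then $x_1\to+\infty$, since no non-constant orbit reaches $z_*$. By the claim, after extraction and a further translation, $z\to z^0$ on compact sets. It remains to treat the two tails. Let $\ell$ be large.

On $[\ell,x_1]$, the hyperbolicity of $z_*$ gives
$$|z-z_*|\lesssim|z(\ell)-z_*|+|z(x_1)-z_*|+\|\Phi\|_\infty.$$
On $(-\infty,-\ell]$, let $z^\perp$ collect the coordinates normal to \eqref{e.curve}. Normal hyperbolicity gives
$$\|z^\perp\|_{L^1\cap L^\infty}\lesssim|z^\perp(-\ell)|+\|\Phi\|_{L^1\cap L^\infty},$$
and we have $|c'|\lesssim|z^\perp|$. So the convergence is uniform.
\end{proof}

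The next lemma expresses that the coefficient of $r^{-\gamma}$ cannot become negative.

\begin{lemma}
\label{l.sign}
There are $\delta_1,\ell>0$ with the following property. Let $z$ solve \eqref{e.z} on $(-\infty,0]$, and suppose that
$$|z-z^0(\cdot-x_0)|\le\delta_1,\qquad|\Phi|\le\epsilon r^\nu,\qquad|z(0)-z_*|\le\epsilon.$$
Then $\zeta_0\ge-C\epsilon r^\nu$ on $[x_0+\ell,0]$, with $C$ independent of $z$, $x_0$ and $\epsilon$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. By \eqref{e.tail}, we can choose $\ell$, and then $\delta_1$, so that $\zeta_0>|\zeta_s|$ at $x_0+\ell$, and so that on $[x_0+\ell,0]$
$$|\zeta_0'+\gamma\zeta_0|\le e,\qquad|\zeta_s|'\le-2|\zeta_s|+e,\qquad|\zeta_u|'\ge2|\zeta_u|-e,$$
where $e=\eta(|\zeta_0|+|\zeta_s|+|\zeta_u|)+O(\epsilon r^\nu)$.

For large $C_1$, the inequality $|\zeta_u|>|\zeta_0|+|\zeta_s|+C_1\epsilon r^\nu$ propagates forward in $x$. It is false at $x=0$, so it never holds.

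Now let $C\gg C_1$. At a zero of the function $\zeta_0-|\zeta_s|+C\epsilon r^\nu$, its derivative is at least
$$(2-\gamma)|\zeta_s|+(\gamma+\nu)C\epsilon r^\nu-2e>0.$$
So this function stays positive.
\end{proof}

\section{A priori estimates}
\label{s.estimates}

\subsection{The initial data}

Choose an even smooth function $\chi$ with $\chi=1$ on $[-3,3]$ and $\chi(4)=-1$. Put
$$w(t,r)=c_0\int_{-1}^1\chi(t+sr)(1-s^2)^{n/2-\gamma-1}ds,$$
where $c_0$ is such that $w(t,0)=\chi(t)$. This is Poisson's solution of $w_{tt}=w_{rr}+(n-2\gamma)w_r/r$. Therefore
$$\widehat\phi=r^{-\gamma}w(t,r)\,\xi$$
solves the linearization of \eqref{e.wave} at the cone, where $t=u+r$. It is even in $t$, and $w=1$ for $|t|+r\le3$.

For small $\epsilon>0$, define $x_\epsilon$ by $e^{\gamma x_\epsilon}=\epsilon$. Take
$$\phi=w(0,r)\,\phi^0(x-x_\epsilon)\qquad\mbox{for }r\le11,$$
and multiply it by a fixed cut-off function so that it vanishes for $r\ge12$. For $r\le3$, take the function $E$ of the rescaled Ricci-flat metric. Continue it by solving $(\log E)'=|p|^2+\kappa$. In terms of $h=r^2/E$, this is the linear equation
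\begin{equation}
\label{e.h}
h'+(n-1+|\phi'|^2)h=r^2S/n=n-1+O(|\phi|^2).
\end{equation}

We obtain a complete scalar-flat metric on $\Sigma$, that is, time-symmetric vacuum data. We call them the \emph{reference data}. They are Ricci-flat for $r\le3$, and induced by \eqref{e.schw} for $r\ge12$. By \eqref{e.tail}, we have $\phi=\epsilon\widehat\phi+o(\epsilon)$ on compact subsets of $\{0<r\le11\}$.

\paragraph{Definition of the set $\cU_\epsilon$.}
Let $\cN$ be the ingoing null ray issuing from the orbit $r=14$ of the initial slice. We label by $u=0$ the outgoing ray issuing from the core of this slice, and we normalize $u\ge0$ by $\sigma=1$ at $x=0$. The ray $\cN$ is a graph $x=x_1(u)$. Put $J=\lceil0.52\,n\rceil$ and, for $1\le j\le J$,
$$\psi_j=\partial_u^jy,\qquad s_j=\partial_u^j\log\sigma,\qquad P_j=|\psi_j|+|\psi_j'|,\qquad N_j=P_j+|s_j|.$$

Consider the compact region bounded by the initial slice, the ray $u=0$ and $\cN$. The reference solution is static in the domain of dependence of $\{r\le3\}$. On the rest of the region we have $r>1$, and the solution is an $O(\epsilon)$ perturbation of the cone. So it exists on the whole region. By differentiable dependence on the data, it has the following properties.

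\smallskip\noindent
(a) On $u=0$, we have $d(z)+\sum_jN_j\lesssim\epsilon$. For each $r_0>0$, we also have $z-z_*=O(\epsilon)$ where $r\ge r_0$.

\smallskip\noindent
(b) On $u=0$, we have $\phi/\epsilon\to\widehat\phi$ locally uniformly in $0<r<5$, as $\epsilon\to0$.

\smallskip\noindent
(c) On the part of $\cN$ which precedes $u=0$, we have $|\phi|+|h-1|\lesssim\epsilon$.

\smallskip
We fix a neighbourhood $\cU_\epsilon$ of the reference data, among invariant vacuum data on $\{r\le15\}$, so small that (a), (b) and (c) hold uniformly on $\cU_\epsilon$. This is possible by Remark~\ref{r.axis}.

\paragraph{Definition of the time $T_*$ and of the domain $\cD$.}
Let $M$ be the development of invariant data on $\Sigma$ or $\widehat\Sigma$ which extend an element of $\cU_\epsilon$. Consider the numbers $T\le5$ such that $M$ contains the region
$$\cD_T=\{0\le u\le T,\ x\le x_1(u)\}$$
together with its axis, with $\nabla r$ spacelike and outward pointing, and with $x_1>0$. Let $T_*>0$ be their supremum, and let $\cD$ be the union of the $\cD_T$ for $T<T_*$.

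\subsection{Two lemmas}

Let $Q_j$ be the sum of all monomials $\sigma^lN_{i_1}\cdots N_{i_k}$ such that
$$0\le l\le j,\qquad k\ge\max(2,l+1),\qquad i_1+\dots+i_k=j+l,$$
all the indices being at least $1$. In such a monomial, the largest index is at most $j$, and the others are at most $(j+1)/2$.

\begin{lemma}
\label{l.commute}
As long as $d(z)$ is small, we have
$$L\psi_j=\sigma(2\dot\psi_j'+n\dot\psi_j)+O(Q_j),\qquad s_j'=O(P_j+Q_j).$$
\end{lemma}

\begin{proof}
By \eqref{e.Edot}, $\dot z$ is a linear combination of $\psi_1$, $\psi_1'$ and $\sigma|\psi_1|^2$, with coefficients which are smooth functions of $z$. The case $j=1$ follows by differentiating \eqref{e.wave} and \eqref{e.constraint}, in view of the definition of $L$.

Each further derivative either raises one index by $1$, or falls on $\sigma$ or on a function of $z$. In the latter cases, it creates a factor $s_1$, $\psi_1$, $\psi_1'$ or $\sigma|\psi_1|^2$. The lemma follows by induction.
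\end{proof}

We now fix $\delta$ so small that Lemmas~\ref{l.green}, \ref{l.shadow} and~\ref{l.commute} apply when $d(z)\le\delta$. Suppose that $d(z)\le\delta$ and $\sigma N_1\le\delta$. After decreasing $\delta$, it follows from \eqref{e.z} that $\kappa\ge\beta$, and that the upper bounds in \eqref{e.small} hold with $2\theta$ in place of $\theta$. In particular,
\begin{equation}
\label{e.sigma}
r^{2\theta n}\lesssim\sigma\lesssim r^\beta.
\end{equation}

\begin{lemma}
\label{l.energy}
Under these assumptions, let $L\psi=\sigma(2\dot\psi'+n\dot\psi)+f$ on $\cD_T$. Suppose that $P=|\psi|+|\psi'|$ is $O(1/r)$. Then
$$\sup_u\int\frac{r^nP^2}{\sigma^{1/2}}\,dx+\iint\frac{r^nP^2}{\sigma^{3/2}}\,dx\,du\ \lesssim\ \int_{u=0}\frac{r^nP^2}{\sigma^{1/2}}\,dx+\iint\frac{r^n|f|^2}{\sigma^{3/2}}\,dx\,du.$$
The same estimate holds on the static cone.
\end{lemma}

\begin{proof}
The function $\Psi=r^{n/2}\psi$ satisfies
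$$2\sigma\dot\Psi'=\Psi''-\kappa\Psi'-U\Psi-r^{n/2}f,\qquad U=\tfrac{n^2}4-\tfrac{n\kappa}2-V.$$
Taking the scalar product with $\sigma^{-3/2}\Psi'$, we get
\begin{multline*}
\partial_u\big(\sigma^{-1/2}|\Psi'|^2\big)-\tfrac12\partial_x\Big(\sigma^{-3/2}\big(|\Psi'|^2-\la U\Psi,\Psi\ra\big)\Big)\\
+\sigma^{-3/2}\Big(\tfrac14(\kappa+2\sigma s_1)|\Psi'|^2+\big\la(\tfrac34\kappa U-\tfrac12U')\Psi,\Psi\big\ra\Big)=-\sigma^{-3/2}r^{n/2}\la f,\Psi'\ra.
\end{multline*}
We have $\kappa+2\sigma s_1\ge\frac12$, $U\ge n^2/5$ and $\frac34\kappa U-\frac12U'\ge n^2/10$.

Integrate over $\cD_{T'}$, for $T'\le T$. By \eqref{e.sigma}, there is no contribution from $x=-\infty$. On $\cN$, the terms in $|\Psi'|^2$ cancel, and the remaining term $\frac12\sigma^{-3/2}\la U\Psi,\Psi\ra$ has the good sign. The source is handled by the Cauchy--Schwarz inequality.

It remains to bound $\int\sigma^{-1/2}|\Psi|^2dx$ by a multiple of $\int\sigma^{-1/2}|\Psi'|^2dx$. This follows from an integration by parts, since $(\sigma^{-1/2})'=-\frac\kappa2\sigma^{-1/2}$.
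\end{proof}

\subsection{The main estimate}

We use the exponents and weights
$$k_j=\max\big(\alpha j,\ \tfrac n2-\beta(J-j)\big),\qquad W_j=r^{\alpha(j-J)}\,r^{n/2}\sigma^{-3/4}.$$
The sequence $(k_j)_{j\ge0}$ is convex, with $k_0=0$, so it is superadditive. Its increments are at most $\beta$, and $k_J=n/2$. Since $(\alpha+\beta)J\ge n+1$, we have $k_j=\alpha j$ for $j\le(J+1)/2$.

As $\alpha J\le0.494\,n+1$, the logarithmic $x$-derivatives of $r^{k_j}$ and of $W_j$ lie in $[\alpha,n/2]$ for $1\le j\le J$. This interval is contained in $(\gamma_1,3n/4)$. So, after conjugation by any of these weights, the kernel $K$ is dominated by a fixed exponentially decreasing kernel.

We define the following norms on $\cD_T$:
$$\bA=\sum_{j<J}\sup r^{k_j}N_j+\sup_u\|r^{n/2}P_J\|_{L^2(dx)},\qquad\bZ=\sum_{j\le J}\|W_jN_j\|_{L^2(dx\,du)}.$$
By Remark~\ref{r.axis}, they are finite and continuous in $T<T_*$. Likewise, $d(z(u,\cdot))$ is continuous in $u$.

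\begin{prop}
\label{p.apriori}
For small $\epsilon$, we have $\bA\lesssim\epsilon$, uniformly in $T<T_*$ and in the data. Moreover, $\sup_{u<T_*}d(z(u,\cdot))$ tends to $0$ with $\epsilon$, uniformly in the data.
\end{prop}

\begin{proof}
By (a) and continuity, it is enough to prove both conclusions on $\cD_T$ under the assumptions $\bA\le\sqrt\epsilon$ and $d(z)\le\delta$. These assumptions give \eqref{e.sigma} and $\sigma N_1\lesssim\bA r^\nu$. So the preceding lemmas apply.

\smallskip\noindent\emph{Step 1. The nonlinear terms.}
In a monomial of $Q_j$, the sum of the exponents $k_i$ is at most $k_{j+l}\le k_j+\beta l$. Hence
$$r^{k_j}Q_j\lesssim\bA^2\qquad(j<J).$$
Alternatively, bound every factor $N_i$ but the highest one by $\bA r^{-\alpha i}$, and bound $\sigma$ by a multiple of $r^\alpha$. This gives
$$\|W_jQ_j\|_{L^2}\lesssim\bA\bZ\qquad(j\le J).$$
We put $\bE=\epsilon+\bA(\bA+\bZ)$.

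\smallskip\noindent\emph{Step 2. The highest derivative.}
Apply Lemma~\ref{l.energy} to $\psi_J$. By (a), \eqref{e.sigma} and Step 1,
$$\sup_u\|r^{n/2}P_J\|_{L^2(dx)}+\|W_JP_J\|_{L^2}\lesssim\bE.$$
In particular, $|\psi_J|\lesssim\bE$ at $x=0$. Integrating in $u$, we get $|\psi_j|\lesssim\bE$ at $x=0$ for all $j\le J$.

\smallskip\noindent\emph{Step 3. The lower derivatives.}
For $j<J$, Lemmas~\ref{l.green} and~\ref{l.commute} give
$$P_j\lesssim\bE\,r^{-\gamma_1}+K*(\sigma P_{j+1}+Q_j).$$
We have $\sigma r^{k_j}\lesssim r^{k_{j+1}}$ and $\sigma W_j\lesssim W_{j+1}$. By Young's inequality and descending induction on $j$,
$$\sup r^{k_j}P_j+\|W_jP_j\|_{L^2}\lesssim\bE.$$
For $j\le J$, the function $s_j$ vanishes at $x=0$. So $|s_j|\lesssim K*(P_j+Q_j)$, and $s_j$ obeys the required bounds as well. Altogether $\bA+\bZ\lesssim\bE$. As $\bA\le\sqrt\epsilon$, this implies $\bA+\bZ\lesssim\epsilon$.

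\smallskip\noindent\emph{Step 4. The distance to the static orbit.}
We now have $|\dot z|\lesssim\epsilon r^{-\alpha}$. Together with (a), this gives
\begin{equation}
\label{e.forcing}
|\Phi|\lesssim\epsilon r^\nu,\qquad z-z_*=O(\epsilon)\ \mbox{ on }\{r\ge r_0\}\mbox{ for each }r_0>0.
\end{equation}
Lemma~\ref{l.shadow} shows that $d(z)$ tends to $0$ with $\epsilon$.
\end{proof}

\begin{coro}
\label{c.outer}
For each $r_0>0$, the derivatives of order at most $4$ of $\phi$, $\log(E/r^2)$ and $\log(\sigma/r)$ are $O(\epsilon)$ on $\cD\cap\{r\ge r_0\}$. In particular, $r\ge4$ on $\cN\cap\cD$.
\end{coro}

\begin{proof}
Use \eqref{e.wave} and \eqref{e.constraint} to trade $x$-derivatives for $u$-derivatives. The ray $\cN$ is then close to the line $u+2r=14$.
\end{proof}

\section{Formation of the singularity}
\label{s.sing}

\begin{prop}
\label{p.time}
If $\epsilon$ is small enough, then $T_*\le4$ for all data in $\cU_\epsilon$.
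\end{prop}

\begin{proof}
Suppose that $T_*>4$ for a sequence of data with $\epsilon\to0$. By Corollary~\ref{c.outer}, a subsequence of $\phi/\epsilon$ converges, locally in $C^2$, on
$$\{0\le u\le4,\ r>0,\ u+2r<10\}.$$
The limit solves the linearized equation on the cone, and it equals $\widehat\phi$ on $u=0$ by (b). Since $P_1\lesssim\epsilon r^{-\alpha}$, the limit and its $x$-derivative are $O(r^{-\alpha})$. By Lemma~\ref{l.energy}, the limit is $\widehat\phi$.

On the ray $u=4$, the function $\zeta_0/\epsilon$ therefore converges pointwise to
$$r^{-\gamma}\big(\chi(4)+O(r)\big)=-r^{-\gamma}\big(1+O(r)\big).$$

On the same ray, Proposition~\ref{p.apriori} gives numbers $x_0$ such that $z-z^0(\cdot-x_0)$ tends uniformly to $0$. As $z\to z_*$ pointwise, we have $x_0\to-\infty$. By \eqref{e.forcing} and Lemma~\ref{l.sign}, the limit of $\zeta_0/\epsilon$ is at least $-Cr^\nu$ for all $r\le1$. This is a contradiction for small $r$.
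\end{proof}

From now on, $\epsilon$ is small enough for Proposition~\ref{p.time} to hold. We check that the breakdown concerns the spacetime, and not only the coordinates.

\begin{prop}
\label{p.boundary}
No sequence of points of $\cD$ along which $u\to T_*$ converges in $M$.
\end{prop}

\begin{proof}
Suppose that such a sequence has a limit, and choose a point $q$ in the chronological future of this limit. Every point of $\cD$ is joined to the axis by a null ray on which $u$ is constant. So the axis of $\cD$ lifts into the $G$-orbit of the compact set $J^-(q)\cap J^+(S_0)$, where $S_0$ is the initial slice. By global hyperbolicity, the axis has a future endpoint in $M$.

Near this endpoint, Bondi coordinates based on the proper time of the axis are regular for $r\le r_0$, for some $r_0>0$ (Remark~\ref{r.axis}). Comparing the two functions $\sigma$ at $r=r_0$, we see that this proper time is a bi-Lipschitz function of $u$.

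For $r\ge r_0$, we have the bounds of Corollary~\ref{c.outer}. By Remark~\ref{r.continuation}, the solution continues smoothly a little beyond $u=T_*$, all the way to $\cN$, with $\nabla r$ spacelike. This continuation lies in $M$, by maximality. As $T_*<5$, this contradicts the definition of $T_*$.
\end{proof}

\begin{coro}
\label{c.extension}
The spacetime $M$ is extendible as a $C^2$ Lorentzian manifold.
\end{coro}

\begin{proof}
By Corollary~\ref{c.outer}, the functions $E$, $\sigma$ and $y$ have $C^2$ extensions across $\{u=T_*,\ 1<r<2\}$. Glue the corresponding chart to $M$. The result is Hausdorff by Proposition~\ref{p.boundary}.
\end{proof}

\section{Proof of Theorem~\ref{t.main} in the open case}
\label{s.open}

Consider the invariant data on $\Sigma$ which extend an element of $\cU_\epsilon$ and are induced by a metric \eqref{e.schw} outside the compact set $\{r\le13\}$ of the reference data. They form a non-empty open set of asymptotically conical data.

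The outgoing ray $\cN'$ which starts from the same orbit as $\cN$ lies in the Schwarzschild region. So $\phi=0$ on $\cN'$. By (c) and Corollary~\ref{c.outer}, we have $|\phi|+|h-1|\lesssim\epsilon$ on $\cN$.

We solve the equations in the strip swept out by the outgoing rays issuing from $\cN$. In this strip, we relabel $u$ so that $\sigma=r$ on $\cN$. Then $u$ ranges over an interval of length at most $28$.

\begin{lemma}
\label{l.far}
For small $\epsilon$, all these rays extend to $r=\infty$ in $M$, and $\sigma/r$ is close to $1$ on the strip.
\end{lemma}

\begin{proof}
We argue by continuity on characteristic rectangles, under the assumption $|\phi|+|\phi'|\le\sqrt\epsilon/r$. Then \eqref{e.h} gives $h-1=O(\sqrt\epsilon/r)$. So $\kappa-1=O(\sqrt\epsilon/r)$, and $\sigma/r$ is close to $1$.

By \eqref{e.wave}, the function $\Psi=r^{n/2}\phi$ satisfies
$$(2\sigma\partial_u-\partial_x)\Psi'=O(|\Psi|+|\Psi'|).$$
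Let $\Gamma(u)$ be the supremum of $r|\Psi'|$ on the ray $u$. Integrating in $x$ from $\cN$, we get $|\Psi|\lesssim\epsilon+\Gamma$.

Now integrate the displayed equation along the ingoing rays, starting from $\cN'$. Along them, $r$ changes by a bounded factor. We find $\Gamma(u)\lesssim\int^u(\epsilon+\Gamma)$, hence $\Gamma\lesssim\epsilon$. This improves the assumption.

Finally, integrating \eqref{e.wave} in $x$ bounds $\dot\phi$ on each rectangle. So Remark~\ref{r.continuation} applies.
\end{proof}

\begin{proof}[End of the proof of (i)]
Consider an ingoing radial null geodesic which leaves $\cN'$ with speed $-1$ in the variable $r$. Along it, $dr/du=-r/(2\sigma)$. So the total decrease of $r$ across the strip is bounded, independently of the starting point. By the Raychaudhuri equation, $r$ is a concave function of the affine parameter. The affine length spent in the strip is therefore bounded too.

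The geodesic cannot be continued in $M$. Indeed, the ray $\cN$ would otherwise lie in the past of a compact subset of $M$, and so it would have an endpoint, contrary to Proposition~\ref{p.boundary}. Thus future null infinity is incomplete.
\end{proof}

\section{Proof of Theorem~\ref{t.main} in the closed case}
\label{s.closed}

\subsection{Closing up the data}

\begin{lemma}
\label{l.close}
The reference metric on $\{r\le15\}$ extends to an invariant scalar-flat metric on $\widehat\Sigma$ which is not Ricci-flat.
\end{lemma}

\begin{proof}
Let $s$ be arc length, with $s=0$ at $r=16$, and let $v=r^{(n+1)/2}$. The metric is scalar-flat when
$$\tfrac{4n}{n+1}\,v_{ss}=(S-n|\phi_s|^2)\,v.$$
Take a non-zero smooth function $\chi_1:\RR\to\one^\perp$ supported in $(0,1)$, and put $\phi=A\sqrt\ell\,\chi_1(s/\ell)$ for $0\le s\le\ell$. As $\ell\to0$, the variation of $v$ on this interval tends to $0$. That of $v_s/v$ tends to $-\frac{n+1}4A^2\int|\chi_1'|^2$, uniformly for bounded $A$.

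Since $v_s(0)>0$, we can choose $\ell$ and $A$ such that $v_s(\ell)=0$. Near $s=\ell$, we have $\phi=0$ and the equation is autonomous. So $v$ is even about $\ell$, and the double is smooth. It is not Ricci-flat, because $r_{ss}(\ell)\neq0$.
\end{proof}

Consider the development of these time-symmetric data, and the Gaussian slices on both sides of the initial one. By the Raychaudhuri equation, a nearby future slice has non-negative mean curvature. Its second fundamental form $II$ does not vanish identically. Pushing it slightly to the future, along the solution $f$ of $(-\Delta+|II|^2)f=1$, makes its mean curvature positive. In the same way, we get a past slice of negative mean curvature.

This pair of barriers persists for all nearby data. Gerhardt's theorem \cite{Ger} provides a maximal Cauchy hypersurface between two such barriers. We thus have a non-empty open set of invariant data on $\widehat\Sigma$ which extend elements of $\cU_\epsilon$, and whose development $M$ contains a maximal Cauchy hypersurface.

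\subsection{Late Cauchy hypersurfaces}

\begin{prop}
\label{p.late}
There is a compact set $\cK\subset M$ such that every smooth spacelike Cauchy hypersurface $S_1$ with $\cK\subset I^-(S_1)$ has negative mean curvature somewhere.
\end{prop}

\begin{proof}
For $u_0\in[T_*/2,T_*)$, let $\Gamma_{u_0}$ be the invariant hypersurface defined by $du/dx=-\sigma/2$. It starts on the axis at $u=u_0$ (see Remark~\ref{r.axis}), and we stop it at $x=x_2$. By \eqref{e.sigma}, we can fix $x_2<0$ so that all these hypersurfaces lie in $\cD$. By \eqref{e.sigma} again, their outer boundaries lie in a single $\cD_T$, with $T_*/2\le T<T_*$. We take for $\cK$ this region, together with its axis.

Away from the axis, $\Gamma_{u_0}$ is spacelike, with future unit normal $\mathbf n=(\partial_x+\sigma\partial_u)/\sqrt{3E}$. We compute
$$\sqrt{3E}\ \mathrm{div}\,\mathbf n=F+\tfrac12(|p|^2+\kappa)+\tfrac12\sigma\,\partial_u\log E.$$
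The last term is $O(\epsilon)$. So $\Gamma_{u_0}$ has negative mean curvature.

Let $S_1$ be as in the statement. The hypersurface $\Gamma_{T_*/2}$ lies in its past. By Proposition~\ref{p.boundary}, the axis of $\cD$ is future inextendible, so it meets $S_1$. Hence there is a first $u_0$ for which $\Gamma_{u_0}$ touches $S_1$, and it does so from the past.

The contact point is not on the outer boundary, which lies in $\cK$. It is not on the axis either. Indeed, the tangent cone of $\Gamma_{u_0}$ there contains two vectors $\frac12\mathbf t\pm\mathbf v$, where $\mathbf t$ is the future unit tangent of the axis and $\mathbf v$ is a unit normal to the core. They cannot both lie on the past side of a spacelike hyperplane.

So the contact is an interior tangency. At this point, the mean curvature of $S_1$ is at most that of $\Gamma_{u_0}$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.main}}

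We use the following classical fact \cite{MT,Ger,Bar}. In a globally hyperbolic vacuum spacetime, two distinct compact CMC Cauchy hypersurfaces are disjoint, and the mean curvature of the later one is at least that of the earlier one.

Suppose that every point of $\cK$ lies in the chronological past of a CMC Cauchy hypersurface. By compactness, a single one has all of $\cK$ in its past. We may assume that it is not earlier than the maximal hypersurface. Its mean curvature is then non-negative, which contradicts Proposition~\ref{p.late}.

Hence there is a point $q\in\cK$ whose chronological future meets no CMC Cauchy hypersurface. In particular, $M$ has no CMC time function.

Finally, let $\ell>0$ be the length of some future timelike curve issuing from $q$. The point $q$ is in the causal future of every CMC Cauchy hypersurface. If such a hypersurface has mean curvature $H>0$, Hawking's theorem bounds the lengths of the timelike curves in its future by $(n+1)/H$. So $H\le(n+1)/\ell$. This proves (ii). The last assertion of the theorem is Corollary~\ref{c.extension}.\qed

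\end{document}
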